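# Polygonization in the Ground State of a Two-Dimensional Dislocation Energy: Walls at the Scale $N^{-1/4}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal elastic energy of $N$ parallel edge dislocations of one slip system which realize a given two-dimensional density is determined up to $o(N)$. The elasticity tensor is arbitrary and nothing is assumed about the arrangement of the dislocations. The correction to the continuum energy is $-\frac34N\log N+cN$, where $c$ is given by a cell problem for branching walls. Minimizers are shown to form walls on the scale $N^{-1/4}$, inside which the dislocations are locally equally spaced at distances of order $N^{-3/4}$. For densities with parabolic sections the cell problem is solved, and the walls are straight and periodic. As a consequence, a three-term expansion is obtained in the critical regime $N\approx|\log\varepsilon|$, without sign or separation assumptions.

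***Keywords:*** dislocations, polygonization, renormalized energy, crystallization

***Mathematics Subject Classification:*** 49J45, 74C05, 74N15, 82B21

## 1 Introduction

When a plastically bent crystal is annealed, its excess edge dislocations gather in parallel walls, which cut the crystal into slightly misoriented subgrains, [2]. This effect is called polygonization. It is the simplest dislocation pattern, and it is commonly attributed to the minimization of elastic energy.

The derivations of plasticity from planar dislocation models do not see this pattern. Cermelli and Leoni compute the renormalized energy of finitely many dislocations in [5]. Garroni, Leoni, and Ponsiglione obtain in [11] a strain-gradient model as the $\Gamma$-limit for $N\approx|\log\varepsilon|$ well-separated dislocations of core radius $\varepsilon$. The separation assumption is removed in [8] in the dilute regime, and by Ginster, [13], in the critical regime. At this order a wall pattern and a square array of spacing $N^{-1/2}$ have the same energy.

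Walls are postulated in pile-up models, [12], and they appear as macroscopic grain boundaries in [9, 10, 16]. Two results are closest to ours. Mora, Rondi, and Scardia prove in [17] that in a quadratic confinement the *mean-field* energy of positive edge dislocations is minimized by one vertical wall. Grabner and Theil show in [14] that $N$ dislocations in a periodic strip have minimal energy $-N\log N+O(N)$, as a single wall does. In both cases the macroscopic problem lets all dislocations lie on one line. Polygonization concerns the opposite case, in which the load forces a two-dimensional density.

For screw dislocations, that is, for the Coulomb gas, this case is treated by Sandier and Serfaty in [20]. The next-order term is $-\frac12N\log N$, the only small scale is $N^{-1/2}$, and the term of order $N$ is the minimum of a renormalized energy. For the optimality of the triangular lattice see the recent preprints [18, 19].

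In this paper we solve the corresponding problem for edge dislocations. The answer has a different form, for the following reason. Walls at distance $h$ have line density $Nh$ and contribute the Read–Shockley term $-N\log(Nh)$. A uniform infinite wall has no long-range stress. Here, however, the walls have to end, and this costs at least $cN^2h^4$. The balance gives $h=N^{-1/4}$ and the coefficient $\frac34$. We prove this picture, identify the term of order $N$, and describe minimizers on both small scales. The results concern one slip system in linearized elasticity. The optimal pattern is explicit when the density has parabolic sections.

Several tools come from elsewhere. The kernel is written as an average of one-dimensional kernels, as by Carrillo and Shu, [4]. The energy inside a wall is bounded by the linear programming method, [6], with a function of Beurling–Selberg type, cf. [3]; the resulting constant is that of the one-dimensional log gas, [21]. We localize by sliding windows, [7], and pass to the limit with measures on patterns, [1, 20]. The cell problem is a relative of the Kohn–Müller functional, [15]. The main new ingredients are a lower bound in which each window selects its own line density (Proposition 3.1) and a sharp inequality for semiconvex functions (Lemma 2.2).

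Sections 1.1 and 1.2 contain the model and the results. Section 2 provides two one-dimensional lemmas. We prove the lower bound in Sections 3.1–3.3 and the upper bound in Section 3.4. Section 3.5 treats the structure of minimizers and Section 3.6 the critical regime.

### 1.1 Setting of the Problem

We write $z=(x,y)$, $\zeta=(\xi,k)$, $\zeta^\perp=(-k,\xi)$, and $\hat f(\zeta)=\int e^{-i\zeta\cdot z}f\,dz$. All Burgers vectors are multiples of $e_1$. Let $\mathcal C$ be an elasticity tensor, positive definite on symmetric matrices and zero on skew ones. Set
$$P(\zeta)=c_{\mathcal C}\,\mathcal C^{-1}(\zeta^\perp\otimes\zeta^\perp):(\zeta^\perp\otimes\zeta^\perp)\asymp|\zeta|^4,\qquad A=\frac{2\pi^2}{P(1,0)},$$
where $c_{\mathcal C}$ makes $p(\sigma)=1/P(\sigma,1)$ a probability density. For a function $q$ on $\mathbb R$ let
$$q^\sharp(x,y)=\int q(y+\sigma x)\,p(\sigma)\,d\sigma .$$
Put $V=(-\log|\cdot|)^\sharp$ and $D(\nu)=\iint V(z-z')\,d\nu\,d\nu$. The function $V(z)+\log|z|$ is $0$-homogeneous and continuous for $z\neq0$, and it vanishes for $x=0$. In the isotropic case $V=-\log|z|+x^2/|z|^2$ and $A=4\pi$.

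The constraint $\operatorname{curl}\beta=e_1\nu$ restricts $\beta_{sym}$ only through the number $\hat\beta_{sym}:(\zeta^\perp\otimes\zeta^\perp)$, which has modulus $|k\hat\nu|$. Minimizing pointwise in $\zeta$ and using (2.1) below, we find for $\nu$ of mass zero that
$$\frac{4\pi^2}{c_{\mathcal C}}\min\Big\{\int_{\mathbb R^2}\tfrac12\mathcal C\beta:\beta\,dz:\ \operatorname{curl}\beta=e_1\nu\Big\}=\frac12\int\frac{k^2}{P(\zeta)}|\hat\nu|^2d\zeta=D(\nu).\tag{1.1}$$

Let $\Sigma$ be a bounded open set with Lipschitz boundary and $d=\operatorname{dist}(\cdot,\mathbb R^2\setminus\Sigma)$. We fix a bounded probability density $\rho$ which vanishes outside $\Sigma$, is positive and $C^1$ in $\Sigma$, and satisfies $|\partial_y\rho|\le C/d$. It may jump at $\partial\Sigma$. For $\mu=\sum_{i=1}^N\delta_{z_i}$ with distinct $z_i\in\mathbb R^2$ define
$$F_N(\mu)=\sum_{i\ne j}V(z_i-z_j)-2N\sum_iV*\rho(z_i)+N^2D(\rho).$$
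This is the renormalized energy of $N$ dislocations in a crystal whose eigenstrain asks for the density $N\rho$.

The same functional governs the confined energy $H_N=\sum_{i\neq j}V(z_i-z_j)+N\sum_iQ(z_i)$. Suppose $\rho$ is its equilibrium density, that is, $2V*\rho+Q\ge c$ with equality on $\Sigma$. Then
$$H_N=N^2\Big(D(\rho)+\int Q\rho\Big)+F_N+N\sum_i(2V*\rho+Q-c)(z_i).\tag{1.2}$$

### 1.2 Outline

Call $x$ *regular* if the vertical line through $x$ meets $\partial\Sigma$ in finitely many points and crosses it at each of them. By the area formula almost every $x$ is regular. Let $\Sigma_x$ be the section of $\Sigma$ and $r=r_x=\rho(x,\cdot)$.

**Definition 1.1.** A *pattern* for $r$ is a random function $u(s,y)$ whose law is invariant under translations in $s$ and which satisfies
$$\mathbb E\int_0^1\!\!\int_{\mathbb R}(u^2+|\partial_yu|^2)\,dy\,ds<\infty,\qquad m:=\partial_s^2u+r\ge0,\qquad \frac1H\int_0^Hu\,ds\xrightarrow{H\to\infty}0\ \text{ in }L^2(\mathbb P\otimes dy).$$
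With $m_y=\partial_s^2u(\cdot,y)+r(y)$, its energy is
$$\mathcal E(u)=\mathbb E\int_{\Sigma_x}\Big[A\int_0^1|\partial_yu|^2ds-\int_{[0,1)}\log m_y(\{s\})\,dm_y(s)\Big]dy .$$
We set $\mathcal W(r)=\inf_u\mathcal E(u)$.

A stationary convex function is constant, so $u=0$ for $y\notin\Sigma_x$. The map $y\mapsto u(\cdot,y)\in L^2_{loc}$ is continuous. Hence $m_y$ is vaguely continuous on $\Sigma_x$, and testing with a cut-off gives
$$\mathbb E\sup_ym_y([-3,3])^2\le C+C\,\mathbb E\int_0^1\!\!\int|\partial_yu|^2 .\tag{1.3}$$
Thus $\mathcal E(u)\in(-\infty,\infty]$. If $\mathcal E(u)$ is finite, then $m_y$ is almost surely purely atomic for almost every $y$. Its atoms are the walls.

**Theorem 1.1.** *The function $x\mapsto\mathcal W(r_x)$ is integrable, and*
$$\inf F_N=-\frac34N\log N+c_\rho N+o(N),\qquad c_\rho=\int\mathcal W(r_x)\,dx-\log2\pi .$$
*The same holds if all points are required to lie in $\Sigma$.*

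By (1.2), this theorem and the next two apply to $H_N$ as well.

Set $L=N^{-1/4}$, choose $R_0$ with $\Sigma\subset B_{R_0}$, and let $I=(-2R_0-1,2R_0+1)$. The configuration seen from $x$ on the horizontal scale $L$ is
$$m^{N,x}=\frac1{NL}\sum_i\delta_{((x_i-x)/L,\;y_i)} .$$
Let $\Pi_N$ be the image of Lebesgue measure on $I$ under $x\mapsto(x,m^{N,x})$, where Radon measures carry the vague topology.

**Theorem 1.2 (Polygonization).** *Let $F_N(\mu_N)=\inf F_N+o(N)$.*

1. *The sequence $\Pi_N$ is tight. Every limit has the form $dx\otimes\Pi_x$, where for almost every $x$ the measure $\Pi_x$ is the law of $m$ for a minimizing pattern for $r_x$.*
2. *Let $J\ge1$ be an integer and $0<\kappa<\frac1{10}$. For all but $o(N)$ indices $i$ there is $d_i>0$ such that $B(z_i,(J+\frac12)d_i)$ contains exactly $2J+1$ dislocations, one in each ball $B(z_i+ld_ie_2,\kappa d_i)$, $|l|\le J$. The empirical laws of $N^{3/4}d_i$ are tight in $(0,\infty)$.*

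**Theorem 1.3 (Periodicity).** *Suppose that $\Sigma_x=(y_-,y_+)$ and $r=\frac\lambda2(y-y_-)(y_+-y)$ there. Let $\ell=(180/(A\lambda))^{1/4}$. Then*
$$\mathcal W(r)=\int r\Big(\frac14-\log(\ell r)\Big)dy .$$
*The minimizing pattern is unique in law. It is given by $m_y=\ell\,r(y)\sum_{j\in\mathbb Z}\delta_{s_0+j\ell}$, with $s_0$ uniform in $[0,\ell)$ and independent of $y$.*

For example, in an isotropic crystal with $\rho=\frac2\pi(1-|z|^2)_+$ one has
$$\inf F_N=-\tfrac34N\log N+\tfrac14(3-\log2880)N+o(N),$$
and minimizers consist asymptotically of straight walls at distance $(45/(4N))^{1/4}$.

**Remark 1.1.** If $r$ has a positive limit at an endpoint of $\Sigma_x$, then $m_y$ tends to a positive multiple of Lebesgue measure there, because $u\to0$. In this case the walls must refine indefinitely towards the boundary.

Finally, we admit cores and arbitrary signs. Let $\Omega\supset\Sigma$ be bounded, let $\varphi\in C_c^\infty(B_1)$ be an even probability density, and put $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$. For finite sums $\mu=\sum b_i\delta_{z_i}$ with $b_i\in\mathbb Z$ and $z_i\in\Omega$ set
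$$E_\varepsilon(\mu)=D(\mu*\varphi_\varepsilon-N\rho)+\Lambda|\mu|(\Omega)$$
if $\mu(\Omega)=N$, and $E_\varepsilon(\mu)=\infty$ otherwise. The last term is a core penalization as in [8, 13].

**Theorem 1.4 (The critical regime).** *There is $\Lambda_0=\Lambda_0(\mathcal C,\varphi)$ such that for fixed $\Lambda\ge\Lambda_0$ and integers $N=N_\varepsilon\asymp|\log\varepsilon|$,*
$$\inf E_\varepsilon=N|\log\varepsilon|-\frac34N\log N+\big(c_\rho+D(\varphi)+\Lambda\big)N+o(N).$$

## 2 Preliminaries

### 2.1 The Energy inside a Wall

For even $q$, Fourier inversion and a change of variables give
$$\iint q^\sharp(z-z')\,d\nu\,d\nu=\frac1{2\pi}\iint\hat q(k)|\hat\nu(\sigma k,k)|^2p(\sigma)\,d\sigma\,dk=\frac1{2\pi}\int\hat q(k)\frac{|k|^3}{P(\zeta)}|\hat\nu|^2d\zeta,\tag{2.1}$$
$$q^\sharp(x,y)=\int q(t)\frac{|x|^3}{P(t-y,x)}\,dt\qquad(x\ne0).\tag{2.2}$$
Note that $\int|k|^3P^{-1}d\xi=1$ for $k\neq0$.

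**Lemma 2.1.** *The function*
$$g(t)=\frac{\sin^2\pi t}{t^2}\int_0^\infty\frac{a^3\,da}{\sinh^2(\pi a)\,(t^2+a^2)}$$
*is nonnegative and vanishes exactly at the nonzero integers. It satisfies $g(t)+\log|t|\to1-\log2\pi$ as $t\to0$. Moreover $\hat g(k)\le\min\{1,\pi/|k|\}$, and $\hat g(k)=\pi/|k|$ for $|k|\ge2\pi$.*

*Proof.* The first claim is clear. Since $\log\sinh a-a\coth a$ is a primitive of $a/\sinh^2a$, the limit equals
$$\lim_{c\to0}\Big(\int_c^\infty\frac{\pi^2a}{\sinh^2\pi a}\,da+\log c\Big)=1-\log2\pi .$$
Write $G(t)=t^{-2}\sin^2\pi t=\int e^{ikt}d\gamma(k)$, where $\gamma\ge0$ is even and supported in $[-2\pi,2\pi]$. Then $g=\int_0^\infty\frac{aG(t)}{G(ia)(t^2+a^2)}da$. The Fourier transform of the integrand is
$$\frac{\pi}{G(ia)}\int e^{-a|k-k'|}d\gamma(k')\le\pi e^{-a|k|},$$
with equality for $|k|\ge2\pi$. Integration in $a$ gives the bound $\pi/|k|$. Finally,
$$\hat g\le\int g=\int_0^\infty\frac{a-e^{-a}\sinh a}{\sinh^2a}\,da=\big[a-a\coth a\big]_0^\infty=1.\qquad\square$$

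### 2.2 The Energy between the Walls

**Lemma 2.2.** *Let $v$ be a stationary random function on $\mathbb R$ such that $m=v''+1\ge0$. Then*
$$\mathbb E\,v(0)^2\ge\frac1{720}\,\mathbb E\sum_{s\in[0,1)}m(\{s\})^5 .$$

*Proof.* Take $v'$ right-continuous. It has no downward jumps and decreases at most at unit rate. Let $s_0$ be an atom. Let $a$ and $b$ be the lengths of the positive and negative parts of the interval $(v'(s_0-),v'(s_0))$, so that $a+b=m(\{s_0\})$.

For $c$ in the positive part let $S(c)=\inf\{s>s_0:v'(s)\le c\}$. This is finite, because a stationary function cannot tend to infinity, and $v'(S(c))=c$. For $c'<c$, the bound $v'(S(c)+h)\ge c-h$ and the positivity of $v'$ on $[s_0,S(c')]$ yield
$$S(c')-S(c)\ge c-c',\qquad v(S(c'))-v(S(c))\ge\tfrac12(c^2-c'^2).$$
Let $E^+$ be the range of $S$. The inverse of $S$ is $1$-Lipschitz, and shifting the interval of levels to $(0,a)$ decreases $|c^2-c'^2|$. Therefore
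$$\int_{E^+}v^2\,ds\ge\int v(S(c))^2dc\ge\frac1{2a}\int_0^a\!\!\int_0^a\frac{(c^2-c'^2)^2}4\,dc\,dc'=\frac{a^5}{45}.$$
A point $s\in E^+$ determines its atom, since $s_0=\sup\{s'<s:v'(s')<v'(s)\}$. Hence the sets $E^+$ of different atoms are disjoint.

Reflection in $s$ gives disjoint sets $E^-$ with $\int_{E^-}v^2\ge b^5/45$. Up to countably many points, $v'>0$ on the sets $E^+$ and $v'<0$ on the sets $E^-$. Since $a^5+b^5\ge(a+b)^5/16$, the claim follows by summing over the atoms and using stationarity. $\square$

## 3 Proofs of the Main Results

### 3.1 The Main Ingredients for Lower Bounds

Let $\mu$ be any configuration of $N$ points and $\nu=\mu-N\rho$. Fix an even smooth function $\eta:\mathbb R\to(0,1]$ with $\eta=1$ on $[-1,1]$ and $\eta(k)=k^{-20}$ for $|k|\ge2$. Set
$$K=N^{3/5},\qquad\eta_K=\eta(\cdot/K),\qquad D_K=\frac12\int\eta_K(k)\frac{k^2}{P}|\hat\nu|^2d\zeta,\qquad\Theta=1+\frac{D_K}N .$$
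The energy degenerates at $k=0$. The first lemma recovers these modes from the fact that walls have to end.

**Lemma 3.1.** *Let $N_{out}=\mu(\mathbb R^2\setminus B_{2R_0})$ and $W(\zeta)=\eta_K(k)(1+k^2)(1+L|\zeta|)^{-4}$. Then*
$$N_{out}^2\le CN\Theta,\qquad\int W|\hat\nu|^2\le CN^2\Theta,\qquad\sum_{i,j}\Big(1+\frac{|z_i-z_j|}L\Big)^{-4}\le CN^2L^2\Theta .$$

*Proof.* Let $\theta$ be smooth, radial and nondecreasing, with $\theta=0$ on $B_{R_0}$ and $\theta=1$ outside $B_{2R_0}$. Then $\partial_y(y\theta)\ge\theta$. Since $\nu$ has mass zero,
$$N_{out}\le\int\partial_y\big(y(\theta-1)\big)d\nu\le CD_K^{1/2}.$$
The last step uses Plancherel's theorem and $y(\theta-1)\in C_c^\infty$.

Next,
$$\int\eta_Kk^2(1+L|\zeta|)^{-4}|\hat\nu|^2\le CL^{-4}D_K\le CN^2\Theta,\tag{3.1}$$
which settles the second bound on $\{|k|\ge1\}$. Choose $\phi\in C_c^\infty(\mathbb R)$ with $|\hat\phi|\ge1$ on $[-1,1]$, and let $\nu'$ be the restriction of $\nu$ to $B_{2R_0}$. For each $\xi$, the function $\hat\phi\,\hat\nu'(\xi,\cdot)$ is the transform of a function supported in a fixed interval. Poincaré's inequality and $|\hat\nu-\hat\nu'|\le N_{out}$ give
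$$\int_{-1}^1|\hat\nu|^2dk\le C\int k^2|\hat\phi|^2|\hat\nu|^2dk+CN_{out}^2 .$$
Multiply by $(1+L|\xi|)^{-4}$, integrate in $\xi$, and use (3.1).

Finally, $(1+|z|)^{-4}$ has an integrable majorant with spectrum in the unit disc, namely a multiple of its convolution with a nonnegative band-limited Schwartz function. So the double sum is at most $CL^2\int_{|\zeta|\le1/L}|\hat\mu|^2$. The second bound and $\rho\in L^2$ finish the proof. $\square$

We now localize. Fix an even function $0\le\alpha\in C_c^\infty((-1,1)^2)$ with $\int\alpha^2=1$. For $\delta\in(0,1]$ and $a\in\mathbb R^2$ let
$$\alpha_\delta=\delta^{-1}\alpha(\cdot/\delta),\quad\chi(x,y)=L^{-1/2}\alpha_\delta(x/L,y),\quad\chi_i=\chi(z_i-a),\quad\mu_a=\sum_i\chi_i\delta_{z_i},$$
$$S_a=\sum_i\chi_i^2,\qquad T_a[R]=\frac1{2\pi}\int_{|k|\ge R}\eta_K\frac{|k|^3}P|\hat\mu_a|^2d\zeta,\qquad n_a=\frac{T_a[0]}{S_a}.$$
Windows with $S_a=0$ are ignored. We have $\int S_a\,da=N$. The number $n_a>0$ plays the role of the line density of the wall in the window. From $|\hat\mu_a|^2\le NS_a$ we get, with $K'=N^{7/10}$,
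$$n_a\le CNK,\qquad T_a[K']\le CN^{-3/10}S_a .\tag{3.2}$$

**Lemma 3.2.** *There is a bounded function $\gamma$ with $\gamma(R)\to0$ as $R\to\infty$ such that, for all $R\ge0$,*
$$\int T_a[R]\,da\le C_\delta N^{7/4}\,\Theta\,\big(\gamma(R)+N^{-1/20}\big).$$

*Proof.* By (3.2) it suffices to consider $R\le|k|\le K'$. We have
$$\int|\hat\mu_a(\zeta)|^2da=\frac1{4\pi^2}\int|\hat\chi(\zeta-\zeta')|^2|\hat\mu(\zeta')|^2d\zeta',\qquad|\hat\chi(\zeta)|^2\le C_{\delta,j}L(1+L|\xi|+|k|)^{-j}$$
for all $j$, and $|\hat\mu|^2\le2|\hat\nu|^2+2N^2|\hat\rho|^2$. Since $\int|k|^3P^{-1}d\xi=1$, the contribution of $\rho$ is at most
$$C_\delta N^2L\int|\hat\rho(\zeta')|^2\int_{|k|\ge R}(1+|k-k'|)^{-2}dk\,d\zeta' .$$
This has the required form, because $N^2L=N^{7/4}$.

For $\nu$, we distinguish $L|\zeta|\ge1$ and $L|\zeta|<1$ to find
$$\eta_K\frac{|k|^3}P\le CW(\zeta)\Big(K'L^4+\frac1{1+R^2}\frac{|k|^3}P\Big).$$
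Moreover, $W(\zeta)\le CW(\zeta')(1+L|\xi-\xi'|+|k-k'|)^{26}$. Integrating first in $\zeta$, we bound the contribution of $\nu$ by
$$C_\delta L\big(K'L^3+(1+R^2)^{-1}\big)\int W|\hat\nu|^2 .$$
It remains to use $K'L^3=N^{-1/20}$ and Lemma 3.1. $\square$

Define the rescaled energy $f_N=N^{-1}F_N+\frac34\log N+\log2\pi$.

**Proposition 3.1.** *For every configuration and every $\delta\in(0,1]$ it holds that $f_N\ge\mathcal L_\delta+\mathcal G_\delta$, where*
$$\mathcal L_\delta=\frac{D_K}N-\frac1N\int S_a\log(N^{-3/4}n_a)\,da-C_\delta N^{-1/5}\Theta,$$
$$\mathcal G_\delta=\frac1N\int\sum_{i\ne j}\chi_i\chi_j\,g^\sharp\big(n_a(z_i-z_j)\big)\,da\ \ge0 .$$
*For $N\ge N(\delta)$ one has $\mathcal L_\delta\ge\frac12\Theta-C_\delta$.*

*Proof.* **Step 1.** *Splitting the kernel.* Write $-\log|t|=v_0+v_1$ with $\hat v_1=(1-\eta_K)\pi/|k|$. Then $v_0$ is continuous and $\iint v_0^\sharp\,d\nu\,d\nu=D_K$. The transform of $v_1^\sharp$ is $2\pi^2(1-\eta_K)k^2/P$. For $K=1$ it is smooth, and its derivatives of every positive order are integrable. By scaling, $|v_1^\sharp(z)|\le C_j(K|z|)^{-j}$ for all $j\ge1$. In particular $\|v_1^\sharp\|_{L^1}\le CK^{-2}$, and so
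$$F_N=D_K-Nv_0(0)+\sum_{i\ne j}v_1^\sharp(z_i-z_j)+O(N^{4/5}).$$

**Step 2.** *Sliding.* With $\omega=\chi*\chi$ we have $\int\chi_i\chi_j\,da=\omega(z_i-z_j)$ and $0\le1-\omega(z)\le C_\delta|z|^2/L^2$. Hence
$$(1-\omega)|v_1^\sharp|\le C_\delta(KL)^{-2}(1+|z|/L)^{-4}.$$
By Lemma 3.1, the sum in Step 1 differs from $\int\sum_{i\ne j}\chi_i\chi_jv_1^\sharp(z_i-z_j)\,da$ by at most $C_\delta N^{4/5}\Theta$.

**Step 3.** *The bound in one window.* Let $n>0$. By Lemma 2.1, the function $v_1-g(n\,\cdot)$ is continuous with value $\log(2\pi n)-1-v_0(0)$ at the origin. Its transform is integrable and satisfies
$$(1-\eta_K)\frac\pi{|k|}-\frac1n\hat g\Big(\frac kn\Big)\ge-\frac{\eta_K}n .$$
Thus (2.1) gives
$$\sum_{i\ne j}\chi_i\chi_j\big[v_1^\sharp(z_i-z_j)-g^\sharp(n(z_i-z_j))\big]\ge-\frac{T_a[0]}n-S_a\big(\log(2\pi n)-1-v_0(0)\big).$$
Choose $n=n_a$ and integrate in $a$. This proves the first claim.

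By Jensen's inequality and Lemma 3.2, $N^{-1}\int S_a\log(N^{-3/4}n_a)\,da\le\log(C_\delta\Theta)$. This proves the second. $\square$

### 3.2 Compactness

**Proposition 3.2.** *Consider a sequence of configurations with $N\to\infty$ and $\Theta$ bounded. Along a subsequence, $D_K/N\to\mathcal D$ and $\Pi_N\to\Pi=dx\otimes\Pi_x$. For almost every $x$, the measure $\Pi_x$ is the law of $m$ for a pattern $u^x$ for $r_x$. These patterns depend measurably on $x$, and*
$$A\int_I\mathbb E\int_0^1\!\!\int|\partial_yu^x|^2\,dy\,ds\,dx\le\mathcal D .$$

*Proof.* **Step 1.** *The limit measure.* Tightness follows from $\int m^{N,x}([-S,S]\times\mathbb R)\,dx\le2S$. The measure $m^{N,x+Lh}$ is a translate of $m^{N,x}$ by $h$, so almost every $\Pi_x$ is stationary. Since $N_{out}=o(N)$, the measure $m$ is almost surely supported in $\{|y|\le2R_0\}$.

**Step 2.** *An estimate for convolutions.* Let $\psi\in C_c^\infty(\mathbb R^2)$ and $\psi_L=L^{-1}\psi(x/L,y)$. By Plancherel's theorem and $L^{-4}=N$,
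$$\|N^{-1}\nu*\partial_y\psi_L\|_{L^2}^2\le\frac{D_K}{2\pi^2N}\,\sup_\zeta\frac{P(\xi,Lk)|\hat\psi(\zeta)|^2}{\eta_K(k)} .$$
We have $N^{-1}\mu*\partial_y\psi_L(x,y)=m^{N,x}*\partial_y\psi(0,y)$. Also, $\rho*\partial_y\psi_L$ converges in $L^2$ to $r_x*\partial_y\psi(0,y)$, where $r_x$ is regarded as a function of $(s,y)$. Lower semicontinuity gives
$$\iint|(m-r_x)*\partial_y\psi(0,y)|^2\,dy\,d\Pi\le\frac{\mathcal D}A\sup_\zeta\,\xi^4|\hat\psi(\zeta)|^2 .\tag{3.3}$$

**Step 3.** *The potential.* Let $\phi_t=t^{-1}\phi(\cdot/t)$ be even mollifiers on $\mathbb R$ with $0\le\hat\phi\le1$. Define $\psi_j\in C_c^\infty$ by
$$\partial_s^2\psi_j=(\phi_{1/j}(s)-\phi_j(s))\,\phi_{1/j}(y),$$
so that $\xi^2|\hat\psi_j|\le1$. The functions $u_j=(m-r_x)*\psi_j$ have uniformly bounded support in $y$. By (3.3), stationarity, and Poincaré's inequality, a subsequence of $(u_j,\partial_yu_j)$ converges weakly in $L^2(\Pi\otimes ds\,dy)$, locally in $s$. The limit $u$ satisfies the asserted bound. As a function of $m$, it commutes with translations in $s$.

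By (3.3) and Poincaré's inequality again, $(m-r_x)*(\phi_j\otimes\phi_{1/j})\to0$. Hence $\partial_s^2u=m-r_x$. Finally, subtract from $u$ its ergodic mean in $s$. This keeps $m$ and does not increase the norm of $\partial_yu$. $\square$

### 3.3 The $\liminf$-inequality

**Proposition 3.3.** *Along the subsequence of Proposition 3.2,*
$$\liminf_{\delta\to0}\,\liminf_{N\to\infty}\mathcal L_\delta\ge\int_I\mathcal E(u^x)\,dx .$$

*Proof.* Only the logarithmic term remains to be estimated. Windows with $a\notin I^2$ carry total weight $\int S_a\,da\le N_{out}=o(N)$. By Jensen's inequality and Lemma 3.2, they contribute at most $o(N)$ to $\int S_a\log(N^{-3/4}n_a)\,da$.

Fix $R,\tau>0$. For a measure $m$ and $y_0\in I$ set $\mathfrak m=m([-1,1]\times[y_0-1,y_0+1])$ and
$$\mathfrak s=\int\alpha_\delta^2(s,y-y_0)\,dm,\qquad\mathfrak t=\frac1{2\pi}\int_{-R}^R\Big|\int\alpha_\delta(s,y-y_0)e^{-iky}dm\Big|^2dk .$$
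Evaluate these at $m=m^{N,x_0}$, where $a=(x_0,y_0)$. Cut the window into $O(1/L)$ squares of side $L$. Then the Cauchy–Schwarz inequality and the third bound of Lemma 3.1 give $\int\mathfrak m^2da\le C$.

We have $S_a=N\mathfrak s$. The middle expression in (2.1) shows that
$$T_a[0]-T_a[R]=N^{7/4}\big(\mathfrak t+o(1)\mathfrak m^2\big)$$
uniformly in $a$. Hence $N^{-3/4}n_a=(\mathfrak t+e_a)/\mathfrak s$, where $\limsup_N\int|e_a|\,da\le C_\delta\gamma(R)$ by Lemma 3.2. It follows that
$$N^{-1}S_a\log(N^{-3/4}n_a)\le\Phi+|e_a|/\tau,\qquad\Phi:=\mathfrak s\log(\mathfrak t/\mathfrak s+\tau).$$
The function $\Phi$ is continuous in $(m,y_0)$ and satisfies $|\Phi|\le C_{\delta,R,\tau}(\mathfrak m+\mathfrak m^{3/2})$. By uniform integrability, $\int_{I^2}\Phi\,da\to\int\!\int_I\Phi\,dy_0\,d\Pi$.

For the limit measures let
$$M_\delta(s,y)=\operatorname*{ess\,sup}_{|y'-y|<2\delta}m_{y'}([s-2\delta,s+2\delta]).$$
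By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$\mathfrak t\le\int\Big(\int\alpha_\delta(s,y-y_0)\,dm_y(s)\Big)^2dy\le\mathfrak s\,\operatorname*{ess\,sup}_{|y-y_0|<\delta}m_y([-\delta,\delta]).$$
Therefore $\Phi\le\int\alpha_\delta^2(s,y-y_0)\log(M_\delta+\tau)\,dm$. Integrate in $y_0$, use stationarity, and let $R\to\infty$. This gives
$$\limsup_N\frac1N\int S_a\log(N^{-3/4}n_a)\,da\le\int\!\!\int_{[0,1)\times\mathbb R}\log(M_\delta+\tau)\,dm\,d\Pi .$$
By vague continuity, $M_\delta(s,y)$ decreases to $m_y(\{s\})$ for $y\in\Sigma_x$ as $\delta\to0$. In view of (1.3), monotone convergence applies as $\delta,\tau\to0$. $\square$

### 3.4 The $\limsup$-inequality

We first replace a pattern by finitely many smooth walls which use almost all of the available density. Let $\tau\in(0,\frac12)$ and $A'=2\pi^2\sup\xi^4/P$.

**Definition 3.1.** A *$\tau$-block at $x$* consists of

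- a length $H$ and a compact set $Y\subset\Sigma_x$;
- a Lipschitz function $U$ and a smooth function $b$, with compact supports contained in $(0,H)\times Y$;
- finitely many smooth functions $M_j\ge0$ and $B_j$ supported in $Y$, with $s_j=B_j/M_j\in(0,H)$ where $M_j>0$.

Writing $\langle\cdot\rangle=H^{-1}\int_0^H\cdot\,ds$, we require $\partial_s^2U=\sum_jM_j(y)\delta_{s_j(y)}-b$ and
$$b<r_x\text{ on }[0,H]\times Y,\qquad\int(r_x-\langle b\rangle)\,dy<\tau,\qquad\int\big\langle b^2+d(x,y)^2|\partial_yb|^2\big\rangle dy<C_0 .\tag{3.4}$$
Here $C_0$ is a large constant depending only on $\rho$. The *cost* of the block is
$$\int\Big[(1+\tau)\big(A\langle|\partial_yU|^2\rangle+A'\langle\partial_yU\rangle^2\big)-\frac1H\sum_jM_j\log M_j\Big]dy .$$
Let $\mathcal W_\tau(x)$ be the infimum of the costs.

Note that $\langle b\rangle=H^{-1}\sum M_j\ge0$. A block at a regular point is also a block at all nearby points. Hence $\mathcal W_\tau$ is upper semicontinuous on the regular points.

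**Lemma 3.3.** *For regular $x$ and every pattern $u$ for $r_x$,*
$$\mathcal W_\tau(x)\le\mathcal E(u)+\tau A\,\mathbb E\int_0^1\!\!\int|\partial_yu|^2 .$$

*Proof.* Assume $\mathcal E(u)<\infty$. We choose small parameters $\kappa,\delta,\delta'$ in this order.

**Step 1.** *Vertical cut-off.* Let $c\in C_c^\infty(\Sigma_x)$ satisfy $0\le c\le1-\kappa$ and $|c'|\le C/\kappa$, with $c=1-\kappa$ at distance at least $\kappa$ from $\partial\Sigma_x$. Replace $(u,m,r)$ by $(cu,cm,cr)$. By Hardy's inequality and dominated convergence, both terms of $\mathcal E$ change by $o(1)$ as $\kappa\to0$. The new $r$ satisfies $d(x,\cdot)|r'|\le C$ uniformly in $\kappa$.

**Step 2.** *Coarse masses and smoothing.* Let $0\le\theta\in C_c^\infty(-\kappa,1+\kappa)$ with $\sum_j\theta(\cdot-j)=1$. Put $\theta_j=\theta(\cdot/\delta-j)$ and $M_j(y)=\int\theta_j\,dm_y$. Since $M_0\ge\theta_0(s)m_y(\{s\})$ for every $s$, stationarity gives
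$$-\frac1\delta\,\mathbb E\int M_0\log M_0\,dy\le-\mathbb E\int_{[0,1)\times\mathbb R}\log m_y(\{s\})\,dm+C\kappa .$$
Now mollify $u,m,r$ in $(s,y)$ on the scale $\delta'$, keeping the notation. By (1.3), the left-hand side changes arbitrarily little for small $\delta'$. The norm of $\partial_yu$ does not increase. All functions vanish for $y$ outside a compact set $Y\subset\Sigma_x$, on which $r<r_x$ and $d|r'|\le C$.

**Step 3.** *Collapsing each piece to a wall.* Let $B_j=\int s\,\theta_j\,dm_y$ and
$$w_j(s,y)=(M_js-B_j)_+-\int(s-t)_+\theta_j(t)\,dm_y(t).$$
Then $\partial_s^2w_j=M_j\delta_{s_j}-\theta_jm$, and $w_j$ vanishes for $s\notin J_j=\delta(j-1,j+2)$.

With $e(s,y)=\partial_yu(s,y)-\partial_yu(\delta j,y)$ we have $\partial_ym=\partial_s^2e+r'$. Two integrations by parts give, on $J_j$,
$$|\partial_yw_j|\le|e|+\frac C\delta\int_{J_j}|e|\,ds+C\delta^2|r'| .$$
Consequently,
$$\frac1\delta\,\mathbb E\|\partial_yw_0\|_{L^2}^2\le C\sup_{|h|\le2\delta}\mathbb E\int|\partial_yu(h,y)-\partial_yu(0,y)|^2dy+C_\kappa\delta^4 .$$
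Mollification does not increase this modulus of continuity. So the right-hand side tends to zero with $\delta$, uniformly in $\delta'$.

**Step 4.** *Choosing a realization.* Let $\psi\in C_c^\infty((0,H);[0,1])$ equal $1$ on $[\sqrt H,H-\sqrt H]$, with $|\psi'|+|\psi''|\le C/\sqrt H$. Summing over those $j$ for which $J_j$ lies in this interval, set
$$U=\psi u+\sum w_j,\qquad b=\psi r-\Big(\psi-\sum\theta_j\Big)m-2\psi'\partial_su-\psi''u .$$
These satisfy the equation in Definition 3.1, and $b=r$ outside two end zones of length $2\sqrt H$.

The suprema of $u$ and of its derivatives over $[0,1]\times\mathbb R$ have finite second moments. The ergodic theorem therefore gives the following almost surely as $H\to\infty$:

- $\sup_{[0,H]\times\mathbb R}(|u|+|\partial_su|)=o(\sqrt H)$, so that $b\le r+o(1)$;
- the end zones contribute $o(1)$ to all averages;
- $\langle\partial_yu\rangle\to0$ in $L^2(dy)$.

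Hence (3.4) holds for large $H$. By Steps 1–3, the expectation of the upper limit of the cost exceeds the asserted bound by an arbitrarily small amount. Choose a realization that does not exceed this expectation, and then $H$ large. $\square$

**Proposition 3.4.** *Let $I_1,\dots,I_n\subset I$ be disjoint compact intervals with $|I\setminus\bigcup I_i|<\tau$. Suppose that for each $i$ there is one $\tau$-block, of cost $c_i$, which is a block at every $x\in I_i$. Then there are configurations in $\Sigma$ with*
$$\limsup_Nf_N\le\sum_i|I_i|\,c_i+C\sqrt\tau,$$
*where $C$ does not depend on the blocks. Without any blocks, there are configurations in $\Sigma$ with $\limsup_Nf_N<\infty$.*

*Proof.* By a wall with profile $M$ we mean the measure $NLM(y)\,dy$ on a graph over the $y$-axis.

**Step 1.** *The main walls.* Compress the $i$-th block horizontally by the factor $L$ and fill $I_i$ with as many adjacent copies as fit. On the copy starting at $x'$ put
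$$U_N=NL^2U\big((x-x')/L,y\big),\qquad b_N=b\big((x-x')/L,y\big),$$
and extend both by zero. Then $\partial_x^2U_N+Nb_N$ is a sum of walls with profiles $M_j$. For $h_N=N^{-1/2}\partial_yU_N$, formula (1.1) reads
$$\frac1ND(\partial_x^2U_N)=\frac12\int\frac{\xi^4}P|\hat h_N|^2d\zeta .$$
The functions $h_N$ converge weakly to the function $\bar h$ which equals the block average $\langle\partial_yU\rangle$ over each $I_i$. They have uniformly bounded support and are $L^2$-equicontinuous under vertical translations. So the transform of $h_N-\bar h$ concentrates where $k/\xi\to0$. Hence
$$\limsup_N\frac1ND(\partial_x^2U_N)\le\sum_i|I_i|\int\big(A\langle|\partial_yU|^2\rangle+A'\langle\partial_yU\rangle^2\big)dy .$$

**Step 2.** *Walls for the unused density.* Let $(\vartheta_l)_{l\ge0}$ be a partition of unity in $\Sigma$ with $d\asymp2^{-l}$ on $\operatorname{supp}\vartheta_l$ and $|\nabla\vartheta_l|\le C2^l$. Put $\rho_l=\vartheta_l(\rho-b_N)\ge0$. Only finitely many $\vartheta_l$ meet the blocks. So (3.4) gives, for large $N$ and all $l$,
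$$a_l:=\int\rho_l\le C\min\{\tau,2^{-l}\},\qquad\|\partial_y\rho_l\|_{L^2}\le C2^l .$$
For each $l$ with $2^l\le\log^2N$, let $\Lambda_j(x)$ be the hat functions of the grid of width $L_l=\tau2^{-l}L$. Replace $N\rho_l$ by vertical walls at the grid points with profiles $L^{-1}\int\Lambda_j\rho_l\,dx$. These walls lie in $\Sigma$.

The replacement adds $\partial_x^2U_l$, where $U_l$ vanishes on the grid lines and solves $-\partial_x^2U_l=N\rho_l$ between them. Thus
$$\sum_lD(\partial_x^2U_l)^{1/2}\le C\sum_lNL_l^2\|\partial_y\rho_l\|_{L^2}\le C\tau^2\sqrt N .$$
By Jensen's inequality, the new walls satisfy
$$-L\sum_{\text{new walls}}\int M\log M\,dy\le\sum_la_l\log\frac{C2^l}{\tau a_l}\le C\sqrt\tau .$$

Let $\bar\mu$ be the sum of all walls and of the remaining $N\rho_l$. It has mass $N$, of which $O(N/\log^2N)$ lies off the walls. The triangle inequality for $D^{1/2}$ and Young's inequality give
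$$\limsup_N\Big[\frac1ND(\bar\mu-N\rho)-L\sum_{\text{walls}}\int M\log M\,dy\Big]\le\sum_i|I_i|c_i+C\sqrt\tau .\tag{3.5}$$
Without blocks we still have $a_l\le C2^{-l}$, and the left-hand side is bounded above.

**Step 3.** *Cutting the walls into segments.* From now on constants may depend on $\tau$ and on the blocks. There are $O(L^{-1}\log^2N)$ walls. They satisfy $M+|M'|\le C$ and have slope at most $CL/M$.

Fix an integer $J$. Cut each wall into pieces of height $N^{-1/2}$, and set aside those on which $\min M<\log^{-4}N$. Cut each other piece into segments of mass $J$ and a remainder of mass less than $J$. The part $\bar\mu'$ of $\bar\mu$ outside the segments has integer mass $N'=O(N/\log^2N)$.

Parametrize a segment by mass, $\Gamma:[0,J]\to\Sigma$, and let $n=NLM$ at its initial point. Then $n\Gamma'=e_2+o(1)$, and so
$$V(\Gamma(t)-\Gamma(t'))=-\log|t-t'|+\log n+o(1)\tag{3.6}$$
uniformly over all segments.

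**Step 4.** *Placing the dislocations.* On each segment place the points $\Gamma(j+X)$, $j=0,\dots,J-1$, with $X$ uniform in $[0,1]$. Draw $N'$ further points from $\bar\mu'/N'$. Make all choices independently. Each component $\bar\mu_c$, which is a segment or $\bar\mu'$, is the intensity of its points. Therefore
$$\mathbb EF_N=D(\bar\mu-N\rho)+\sum_c\Big[\mathbb E\sum_{i\ne j\text{ in }c}V(z_i-z_j)-D(\bar\mu_c)\Big].\tag{3.7}$$
For $\bar\mu'$ the bracket equals $-D(\bar\mu')/N'\le CN'$. For a segment, (3.6) and Stirling's formula show that it equals
$$-J\log n-2\sum_{j=1}^{J-1}\log j!+J^2\log J-\tfrac32J^2+o(1)=-J\log(2\pi n)+O(\log J)+o(1).$$
The parts set aside contribute $o(N)$ to $\sum\int NLM\log(NLM)\,dy$. Hence $\limsup_N\mathbb Ef_N$ exceeds the left-hand side of (3.5) by at most $CJ^{-1}\log J$. Choose good realizations and let $J\to\infty$ slowly. $\square$

*Proof of Theorem 1.1 and of Theorem 1.2 (1).* Take almost minimizers along a subsequence realizing $\liminf_N\inf f_N$. By Propositions 3.4 and 3.1, $\Theta$ is bounded. Propositions 3.2 and 3.3 provide patterns $u^x$, both of whose energy terms are integrable in $x$, with
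$$\int_I\mathcal E(u^x)\,dx\le\liminf_N\inf f_N .$$
By Lemma 3.3, the functions $\mathcal W_\tau$ have a common integrable majorant. Moreover, the measurable function $\mathcal W_0=\limsup_j\mathcal W_{1/j}$ satisfies $\mathcal W_0(x)\le\mathcal W(r_x)\le\mathcal E(u^x)$.

Let $e>\mathcal W_\tau$ be integrable. At each regular Lebesgue point $x$ of $e$ there is a block of cost less than $e(x)$, and it is a block on all small intervals around $x$. Vitali's covering theorem and Proposition 3.4 give
$$\limsup_N\inf f_N\le\int_Ie\,dx+C\sqrt\tau,$$
even for configurations in $\Sigma$. By Fatou's lemma, $\limsup_N\inf f_N\le\int_I\mathcal W_0$. Thus $\mathcal W_0(x)=\mathcal W(r_x)=\mathcal E(u^x)$ almost everywhere, and Theorem 1.1 follows.

For any almost minimizing sequence, Propositions 3.1–3.3 now give $\int\mathcal E(u^x)\,dx\le\int\mathcal W(r_x)\,dx$. This is Theorem 1.2 (1). $\square$

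### 3.5 The Structure of Minimizers

*Proof of Theorem 1.2 (2).* It suffices to argue along a subsequence as in Proposition 3.2. We write $o$ for quantities that vanish as first $N\to\infty$ and then $\delta\to0$. By Propositions 3.1 and 3.3, $\mathcal G_\delta=o$. Give the pairs $(a,i)$ the probability measure $\mathbb Q=N^{-1}\chi_i^2\,da$. Its marginal in $i$ is uniform. Write $z_{ij}=n_a(z_j-z_i)$.

**Step 1.** *Neighbors lie on the sites of a wall.* Under $\mathbb Q$, the variable $N^{-3/4}n_a$ has mean at most $C_\delta$ by Lemma 3.2. Its logarithm has mean at least $-C$ by Proposition 3.1. So for fixed $\delta$ it is tight in $(0,\infty)$.

The law of $L^{1/2}\chi_i$ does not depend on $N$ and has no atom at $0$. Since $N^{-3/4}\ll L$, with probability tending to one we have $\chi_j\ge\chi_i/2$ whenever $|z_{ij}|\le J+2$.

Call $(a,i)$ *clean* if every $z_{ij}$ with $j\ne i$ and $|z_{ij}|\le J+2$ lies within $\kappa$ of $\mathbb Ze_2\setminus\{0\}$. The function $g^\sharp$ is lower semicontinuous, and by (2.2) it is positive off that set. Hence $\mathcal G_\delta=o$ implies $\mathbb Q(\text{clean})=1-o$.

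**Step 2.** *A lower bound on the number of neighbors.* Let $h(t)=(1-|t|/(J+1-\kappa))_+$. Then $\hat h\ge0$ and $\hat h(0)=J+1-\kappa$. By (2.1) and (3.2), for $n_a\ge N^{0.72}$ and large $N$,
$$\sum_{i,j}\chi_i\chi_jh^\sharp(z_{ij})\ge\frac{T_a[0]-T_a[K']}{n_a}\min_{|k|\le K'}\hat h(k/n_a)\ge(J+1-2\kappa)S_a .$$
Let $c_l=1-|l|/(J+1)$, so that $\sum_{0<|l|\le J}c_l=J$. We claim that
$$h^\sharp\le\sum_{0<|l|\le J}c_l\mathbf 1_{B(le_2,\kappa)}+C_{J,\kappa}\,g^\sharp .$$
Near $le_2$ this holds because $h(l)<c_l$. On the rest of a small neighborhood of $\{0\}\times\operatorname{supp}h$, the function $g^\sharp$ has a positive lower bound. Outside this neighborhood, (2.2) gives $h^\sharp\le C|x|^3|z|^{-4}\le Cg^\sharp$. This proves the claim. It follows that
$$\sum_{0<|l|\le J}c_lX_l\ge J-2\kappa-o,\qquad X_l=\frac1N\int\sum_{z_{ij}\in B(le_2,\kappa)}\chi_i\chi_j\,da .$$

**Step 3.** *All sites are occupied.* Tile the plane by squares of side $1/(2n_a)$. For any set $\mathcal B$ of indices,
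$$\sum_{\text{squares}}\Big(\sum_{i\in\mathcal B\text{ in the square}}\chi_i\Big)^2\le\sum_{i\in\mathcal B}\chi_i^2+C\sum_{i\ne j}\chi_i\chi_jg^\sharp(z_{ij}).$$
Apply this to the set of all indices and to the set of those that are not clean. By the Cauchy–Schwarz inequality, pairs with a member that is not clean contribute $o$ to $X_l$.

Among clean indices the relation $z_{ij}\in B(le_2,\kappa)$ is one-to-one. Hence $X_l\le\pi_l^{1/2}+o$, where $\pi_l$ is the probability that $i$ is clean and has a clean partner at the site $l$. Step 2 now forces $\pi_l\ge1-C_J\kappa-o$ for every $l$.

So with probability at least $1-C_J\kappa-o$ the asserted geometry holds with $d_i=1/n_a$. The assertion does not involve $\delta$, and it becomes stronger as $\kappa$ decreases. It therefore holds for all but $o(N)$ indices. Since $d_i$ is comparable to the distance from $z_i$ to its nearest neighbor, tightness follows from Step 1. $\square$

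*Proof of Theorem 1.3.* Let $u=rv$ be a pattern of finite energy. It vanishes at $y_\pm$, and $-r''=\lambda$. An integration by parts and a density argument give
$$\int|\partial_yu|^2dy\ge\int\big(r^2|\partial_yv|^2+\lambda rv^2\big)dy .$$
For almost every $y$, the measure $\partial_s^2v+1=m_y/r$ is atomic and has intensity one. Denote the masses of its atoms in $[0,1)$ by $l_j$. Lemma 2.2 yields
$$\mathcal E(u)\ge A\int r^2\,\mathbb E|\partial_yv|^2dy+\int r\Big[\mathbb E\sum_jl_j\Big(\frac{A\lambda}{720}l_j^4-\log l_j\Big)-\log r\Big]dy .$$
The function $A\lambda l^4/720-\log l$ has its unique minimum $\frac14-\log\ell$ at $l=\ell$. This proves the lower bound. It is attained by $v=-\frac{\ell^2}2(t^2-t+\frac16)$, where $t$ is the fractional part of $(s-s_0)/\ell$, because this $v$ has mean square $\ell^4/720$.

In the case of equality, $\partial_yv=0$, all atoms have mass $\ell$, and $\mathbb Ev^2=\ell^4/720$. The mean gap between consecutive atoms is then $\ell$. On a gap of length $h$ we have $v''=-1$, so that $\int v^2\ge h^5/720$. By Jensen's inequality all gaps equal $\ell$. $\square$

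### 3.6 The Critical Regime

*Proof of Theorem 1.4.* **Step 1.** *Upper bound.* Use the random configurations of Proposition 3.4. The diagonal terms and the penalization contribute $N(|\log\varepsilon|+D(\varphi)+\Lambda)$. The remaining expectation is (3.7), with $\bar\mu*\varphi_\varepsilon$ in the first term and with the kernel $V*\varphi_\varepsilon*\varphi_\varepsilon$ in the brackets. By (1.1),
$$D(\bar\mu*\varphi_\varepsilon-N\rho)^{1/2}\le D(\bar\mu-N\rho)^{1/2}+CN\varepsilon .$$
Since $n\varepsilon\to0$, the estimates for the brackets persist by dominated convergence. This proves the upper bound.

**Step 2.** *Decomposition into scales.* Let $\mu$ be an almost minimizer and $\Lambda\ge1$. Write $\mu$ as a sum of $M=N+2M_-\le CN^2$ charges $b_i=\pm1$, of which $M_-$ are negative. For a measure $\nu$ let
$$e_t(\nu)=\frac1t\iint\nu(\{a<y+\sigma x<a+t\})^2\,da\,p(\sigma)\,d\sigma .$$
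This form has the kernel $((1-|\cdot|/t)_+)^\sharp$. Hence $D=\int_0^\infty e_t\,dt/t$ on measures of mass zero. Split this integral at $t_0=N^{-3}$, writing $D=D_<+D_>$. The kernel of $D_<$ is $q^\sharp$, where
$$q(t)=\big(\log(t_0/|t|)-1+|t|/t_0\big)\mathbf 1_{|t|<t_0}.$$
We have $q^\sharp*\rho\le Ct_0$, $q^\sharp(z)\le Ct_0/|z|$, and $D_<(\varphi_\varepsilon)\ge\log(t_0/\varepsilon)-1+D(\varphi)$. The kernel of $D_>$ is $C/t_0$-Lipschitz and equals $1-\log t_0$ at the origin.

**Step 3.** *Small scales.* The mass $\theta_i$ of $\varphi_\varepsilon(\cdot-z_i)$ in one of the strips is at most $\kappa_t=\min\{1,Ct/\varepsilon\}$. Let $Z=\sum b_iX_i$, with independent Bernoulli variables $X_i$ of mean $\theta_i/\kappa_t$. Then
$$\Big(\sum b_i\theta_i\Big)^2=\sum\theta_i^2-2\kappa_t\sum_{b_i=-1}\theta_i+\kappa_t^2\,\mathbb E[Z(Z-1)] .$$
The last term is nonnegative because $Z$ is an integer. After integration,
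$$e_t(\mu*\varphi_\varepsilon)=Me_t(\varphi_\varepsilon)-2\kappa_tM_-+G_t,\qquad G_t\ge0 .$$

Join charges at distance less than $N^{-10}$ into clusters. Let $\mathcal A$ be the union of the clusters with negative net charge, and let $-N_-$ be its charge. We claim that $G_t\ge N_-$ for $C\varepsilon\le t\le N^{-15}$.

In this range $\kappa_t=1$. So $Z$ can be realized as the charge in the strip after each point has been displaced independently according to $\varphi_\varepsilon$. By (2.2), the slopes $\sigma$ for which some strip contains displaced points from both $\mathcal A$ and its complement have probability at most $CM^2tN^{10}\le\frac12$. For any other slope, use $Z(Z-1)\ge-2Z$ on the strips that meet $\mathcal A$. This gives $t^{-1}\int Z(Z-1)\,da\ge2N_-$ and proves the claim.

Now $\int_0^{t_0}\kappa_t\,dt/t\le\log(t_0/\varepsilon)+C$. Thus the terms proportional to $M_-$ add up to at least $(2\Lambda-C)M_-$, where $C$ depends only on $\mathcal C$ and $\varphi$. This is nonnegative for $\Lambda\ge\Lambda_0$. The cross term with $\rho$ is $O(MNt_0)=O(1)$. Consequently,
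$$E_\varepsilon(\mu)\ge N\big(\log(t_0/\varepsilon)-1+D(\varphi)+\Lambda\big)+\tfrac12N_-|\log\varepsilon|+D_>(\mu*\varphi_\varepsilon-N\rho)-C.\tag{3.8}$$
Comparison with Step 1 gives $N_-\le C\log N$ and $D_>(\mu*\varphi_\varepsilon-N\rho)\le CN\log N$.

**Step 4.** *Large scales.* Collapse each cluster, whose diameter is at most $CN^{-8}$, to a point. Delete the negative clusters and $N_-$ positive unit charges. Separate coincident charges by less than $N^{-8}$. The result $\tilde\mu$ consists of $N$ distinct positive unit charges.

In the seminorm $D_>^{1/2}$, the small displacements and the removal of the mollifier cost $o(1)$. Each deleted dipole costs $O(\sqrt{\log N})$, because $\Omega$ is bounded. Hence
$$D_>(\mu*\varphi_\varepsilon-N\rho)=F_N(\tilde\mu)-\sum_{i\ne j}q^\sharp(z_i-z_j)+N(1-\log t_0)+o(N),\tag{3.9}$$
where the $z_i$ are now the points of $\tilde\mu$.

By (3.2), $n_at_0\to0$ uniformly, and so $q\le g(n_a\,\cdot)$ by Lemma 2.1. Also $(1-\omega)q^\sharp\le C_\delta t_0/L$. Therefore $\sum_{i\ne j}q^\sharp(z_i-z_j)\le N\mathcal G_\delta+o(1)$. Proposition 3.1 gives, for every $\delta$,
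$$f_N(\tilde\mu)-\frac1N\sum_{i\ne j}q^\sharp(z_i-z_j)\ge\mathcal L_\delta-o(1).$$
The left-hand side is bounded above by Step 1, so $\Theta$ is bounded. By Proposition 3.3 its lower limit is at least $\int\mathcal W(r_x)\,dx$. Inserting this in (3.9) and (3.8) proves the lower bound. $\square$
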